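\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}

\newcommand{\N}{\mathbb N}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\A}{\mathcal A}
\newcommand{\eps}{\varepsilon}

\title{Rigid rank one systems and a question of King}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study weak limits of powers of rank one transformations, including rigid Toeplitz systems given by Bratteli diagrams. King asked in 1986 whether every ergodic self-joining of a rank one transformation is a weak limit of off-diagonal joinings. We show that the answer is no. We construct rigid rank one transformations with a two-to-one ergodic self-joining that lies outside even the closed convex hull of the off-diagonal joinings. The transformation can be chosen weakly mixing. It can also be chosen to be a uniquely ergodic Toeplitz subshift of topological rank at most three over any given infinite odometer. The question has a negative answer for rank one flows as well.
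\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

This paper concerns the weak limits of powers of measure-preserving transformations of rank one. A transformation $T$ of a probability space $(X,\mu)$ is rigid if the identity is a limit of powers $T^{k}$ with $k\to\infty$. Rigidity is the simplest instance of a more general problem. Each power defines an \emph{off-diagonal} self-joining
\[
\Delta_k(A\times B)=\mu(A\cap T^{-k}B),
\]
and one asks which self-joinings of $T$ are limits of the $\Delta_k$.

For Bratteli--Vershik systems such limits can often be read from repetitions in the diagram. Partial rigidity of finite rank systems is obtained in this way in \cite{Dan,DMR}. Bruin, Karpel, Oprocha and Radinger \cite{BKOR} use this approach to prove rigidity for several classes of Toeplitz systems, and for measures that are extended from an odometer subdiagram. In the latter case a single tower carries almost all the measure, so the system has rank one.

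For rank one transformations the powers are known to account for a great deal. King's weak closure theorem \cite{K86} states that every transformation commuting with $T$ is a limit of powers. In the same paper \cite[p.~382]{K86} King asked for the natural extension of this result.

\begin{quote}
\emph{Is every ergodic self-joining of a rank one transformation a weak limit of off-diagonal joinings?}
\end{quote}

The weak closure theorem gives a positive answer for one-to-one joinings. King \cite{K01} also gave a positive answer for transformations with flat stacks, which means that the top of the tower returns almost entirely to its base. See \cite[Theorem~7.1]{JRR} for flows and \cite[Section~2]{CE} for a version in the strong operator topology. The flat stack case covers the generic transformation and almost every interval exchange. For an arbitrary rank one transformation and an ergodic self-joining $\lambda$, Ryzhikov showed that some limit of off-diagonal joinings dominates $\frac12\lambda$; see \cite{Ryz,JRR}. The question itself is recorded as open in \cite{JRR,CE}. For $\Z^2$-actions the weak closure theorem already fails, by Downarowicz and Kwiatkowski \cite{DK}.

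We answer King's question in the negative. We construct a rigid rank one transformation, an ergodic self-joining $\lambda$, and three disjoint sets $A_0,A_1,A_2$ such that
\[
\sum_{c=0}^2\lambda(A_c\times A_c)=0,
\qquad\text{while}\qquad
\sum_{c=0}^2\mu(A_c\cap T^{-k}A_c)\ge\frac1{16}\quad\text{for all }k\in\Z .
\]
So $\lambda$ is not even a limit of convex combinations of off-diagonal joinings. The joining is two-to-one, which is the smallest multiplicity that the weak closure theorem allows. The transformation can be a Toeplitz subshift, or it can be weakly mixing.

Our transformations are three-point extensions, and $\lambda$ pairs distinct points of a fibre. The construction rests on a word $W$ over three letters that can be continued periodically in two ways, with periods $3R$ and $3R+3$. In each continuation, the shift by a third of the period changes every letter. However, no single shift comes close to doing this in both. We use both continuations at each stage of an infinite sequence of stages. The one word $W$ then gives rank one, and the three shifted copies give $\lambda$. The conflict between the two periods keeps all powers away from $\lambda$.

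Several of the tools are classical. We use bijective substitutions and the product structure of their correlations, as in \cite{Que}. The word $W$ is chosen at random, in the spirit of Ornstein's construction \cite{Orn}. Weak mixing is obtained from Chacon's spacer \cite{Cha}. The Toeplitz model comes from inserting a few constant columns, in the spirit of \cite{DL}.

The paper is organized as follows. Section~\ref{sec:prelim} contains definitions and the results that we quote. In Section~\ref{sec:subst} we construct the substitutions. In Section~\ref{sec:main} we use them to build rank one transformations and prove the estimate above. Section~\ref{sec:examples} gives the Toeplitz example, the weakly mixing example and the flow. Section~\ref{sec:open} lists some open problems. The main results are Theorems~\ref{thm:main}, \ref{thm:toeplitz} and~\ref{thm:wm}.

\section{Preliminaries}\label{sec:prelim}

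All transformations are invertible and preserve a non-atomic standard probability space $(X,\mu)$. Relations between sets hold modulo null sets.

\subsection{Rigidity, rank one and self-joinings}

\begin{dfn}
A transformation $T$ is \emph{rigid} if there are $k_n\to\infty$ such that $\mu(A\triangle T^{-k_n}A)\to0$ for every measurable set $A$.

It has \emph{rank one} if there are Rokhlin towers $\{T^tC_n:0\le t<h_n\}$ such that for every measurable $A$ there are unions $A_n$ of levels of the $n$-th tower with $\mu(A\triangle A_n)\to0$. It has \emph{flat stacks} if the towers can be chosen so that also $\mu(C_n\triangle T^{h_n}C_n)/\mu(C_n)\to0$.
\end{dfn}

Rank one transformations are ergodic. See \cite{Fer} for this fact and for the equivalent definitions of rank one.

A \emph{self-joining} of $T$ is a $T\times T$-invariant probability measure on $X\times X$ with both marginals equal to $\mu$. Self-joinings converge \emph{weakly} if they converge on every measurable rectangle. A self-joining is \emph{two-to-one} if its conditional measures, given either coordinate, are uniform on two points.

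\begin{thm}[King \cite{K86,K01}]\label{thm:king}
Let $T$ have rank one.
\begin{enumerate}
\item If a transformation $S$ commutes with $T$, then the self-joining carried by the graph of $S$ is a weak limit of off-diagonal joinings.
\item If $T$ has flat stacks, then every ergodic self-joining is such a limit.
\end{enumerate}
\end{thm}

\subsection{Substitutions, Bratteli diagrams and Toeplitz systems}

Throughout, the alphabet is $\A=\Z/3\Z=\{0,1,2\}$. A \emph{substitution of length $q$} assigns to each $c\in\A$ a word $\theta(c)=\theta(c)_0\cdots\theta(c)_{q-1}$. It is \emph{bijective} if $c\mapsto\theta(c)_i$ is a permutation of $\A$ for each $i$.

We use the terminology of \cite{BKOR} for Bratteli diagrams. A sequence of substitutions $(\sigma_n)_{n\ge0}$ defines an ordered diagram with a simple hat and with vertex sets $V_n=\A$ for $n\ge1$. The edges entering $c\in V_{n+2}$ have labels $0,1,2,\dots$ in increasing order, and the edge with label $i$ starts at $\sigma_n(c)_i\in V_{n+1}$.

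Suppose that for each $n$ the three words $\sigma_n(c)$ have the same length, contain all letters, and have a common first letter and a common last letter. Then the diagram is simple and properly ordered and has equal row sums. Its Vershik map is a minimal homeomorphism of topological rank at most three.

\begin{thm}[\cite{DM,GJ}]\label{thm:DMGJ}
Such a Bratteli--Vershik system is topologically conjugate to an odometer or to a Toeplitz subshift.
\end{thm}

Indeed, by \cite{DM} the system is an odometer or is expansive, and by \cite{GJ} it is Toeplitz in the second case.

\subsection{Symmetric distributions of pairs of letters}

For $a\in\A$ let $e_a=(\cos\frac{2\pi a}3,\sin\frac{2\pi a}3)\in\R^2$. Then $e_0+e_1+e_2=0$, and $\langle e_a,e_b\rangle$ equals $1$ if $a=b$ and $-\frac12$ otherwise. We write $\|\cdot\|$ for the $\ell^1$-norm of measures on $\A^2$.

The probability measures on $\A^2$ that are invariant under every permutation of $\A$, applied to both coordinates, are the measures $\pi_\rho$ given by
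\[
\pi_\rho(a,a)=\frac{1+2\rho}9,\qquad \pi_\rho(a,b)=\frac{1-\rho}9\quad(a\ne b),\qquad -\tfrac12\le\rho\le1 .
\]
The parameter is the correlation: $\rho=\sum_{a,b}\pi_\rho(a,b)\langle e_a,e_b\rangle$. The map $\rho\mapsto\pi_\rho$ is affine. The measure $\pi_0$ is uniform, and $\pi_1$ is uniform on the diagonal.

\section{Bijective substitutions covered by one word}\label{sec:subst}

\subsection{A word with two periodic continuations}

Let $R$ be a positive multiple of $3$ and let $v=v_0v_1\cdots v_R\in\A^{R+1}$. Put
\[
m_t=-v_t-v_{t+1}\quad(0\le t<R),\qquad m_*=-v_0-v_R .
\]
If $v_t\ne v_{t+1}$, then $m_t$ is the remaining letter of $\A$, and similarly for $m_*$. We call $v$ \emph{admissible} if $v_t\ne v_{t+1}$ for $0\le t<R$ and $v_R\ne v_0$. Define a word of length $3R$, made of three parts of length $R$, by
\[
W=(v_1\cdots v_R)\,(m_0\cdots m_{R-1})\,(v_0\cdots v_{R-1}).
\]
Let $Z_1\in\A^\Z$ be the periodic sequence that repeats $W$, starting at position $0$. Let $Z_2\in\A^\Z$ repeat the word $W\,v_R\,m_*\,v_0$ in the same way. With $R_1=R$ and $R_2=R+1$, the sequence $Z_z$ has period $3R_z$.

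\begin{lem}\label{lem:sheets}
If $v$ is admissible, then $Z_z(i)$, $Z_z(i+R_z)$ and $Z_z(i+2R_z)$ are distinct for $z=1,2$ and all $i\in\Z$. In particular, each letter occurs $R_z$ times in a period of $Z_z$.
\end{lem}

\begin{proof}
It suffices to take $0\le i<R_z$. For $z=1$ the three letters are $v_{i+1},m_i,v_i$. For $z=2$ they are $v_{i+1},m_{i+1},v_{i+2}$ if $i\le R-2$. They are $v_R,v_0,m_*$ if $i=R-1$, and $m_0,v_1,v_0$ if $i=R$.
\end{proof}

So the shifts by $\pm R_z$ change every letter of $Z_z$. The next lemma shows that, for a suitable $v$, no other shift comes close to this. For $j\in\Z$ let
\[
\nu_z(j)=\frac1{3R_z}\sum_{i=0}^{3R_z-1}\delta_{(Z_z(i),\,Z_z(i+j))} .
\]

\begin{lem}\label{lem:random}
Let $\eta>0$. For every sufficiently large $R\in3\N$ there are an admissible $v$ and numbers $\rho_z(j)\in[-\frac12,1]$ such that, for $z=1,2$ and all $j\in\Z$,
\[
\|\nu_z(j)-\pi_{\rho_z(j)}\|\le\eta,
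\qquad\text{and}\qquad
\rho_z(j)\ge-\tfrac14\ \text{ unless }\ j\equiv\pm R_z\pmod{3R_z}.
\]
\end{lem}

\begin{proof}
Choose $v_0$ uniformly in $\A$ and put $v_{t+1}=v_t+\xi_t$, where the $\xi_t$ are independent uniform signs $\pm1$. Then $v$ is admissible with probability at least $\frac12$, because given $v_0,\dots,v_{R-1}$ the letter $v_R$ is uniform on two values.

Every permutation of $\A$ is an affine map, so it commutes with the operation $(a,b)\mapsto-a-b$. It also preserves the law of $v$. Therefore $\E\,\nu_z(j)=\pi_{r_z(j)}$, where
\[
r_z(j)=\frac1{3R_z}\sum_{i=0}^{3R_z-1}\E\langle e_{Z_z(i)},e_{Z_z(i+j)}\rangle .
\]
The function $r_z$ is even and has period $3R_z$.

\smallskip\noindent\emph{Step 1: the expected correlations.}
Put $\omega=-\frac12$. If the difference of two letters is a sum of $l$ independent uniform signs, then the expected inner product of the corresponding vectors is $(\cos\frac{2\pi}3)^l=\omega^l$. In $\A$ we have $m_t=v_t-\xi_t=v_{t+1}+\xi_t$. This gives the following values of $l$, where $\ell(d)=\max\{d,1-d\}$:
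\[
\begin{array}{c|c|c|c}
\text{pair} & (v_t,v_{t+d}) & (m_t,m_{t+d}),\ d\ne0 & (m_t,v_{t+d})\ \text{ or }\ (v_{t+1},m_{t+d})\\ \hline
l & |d| & |d|+1 & \ell(d)
\end{array}
\]
Below, $o(1)$ tends to zero as $R\to\infty$, uniformly in $j$. At most six terms of $r_z(j)$ involve the three extra letters of $Z_2$, and we absorb them in $o(1)$. Since $r_z$ is even, there are three cases.

\emph{Case 1: the distance from $j$ to $R_z\Z$ exceeds $\sqrt R$.} Then the two letters in each term have indices at least $\sqrt R-3$ apart. So $r_z(j)=o(1)$.

\emph{Case 2: $j\equiv d\pmod{3R_z}$ with $|d|\le\sqrt R$.} If $d=0$, then $r_z(j)=1$. Otherwise, all but $O(\sqrt R)$ terms compare two letters in the same part of $W$. Hence
\[
r_z(j)=\tfrac13\big(2\omega^{|d|}+\omega^{|d|+1}\big)+o(1)=\tfrac12\omega^{|d|}+o(1).
\]

\emph{Case 3: $j\equiv R_z+d\pmod{3R_z}$ with $|d|\le\sqrt R$.} Now all but $O(\sqrt R)$ terms compare a letter in one part of $W$ with a letter in the next part, in cyclic order. The three kinds of pairs are
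\begin{align*}
&(v_{t+1},m_{t+d}),\quad (m_t,v_{t+d}),\quad (v_t,v_{t+d+1}) &&\text{if } z=1,\\
&(v_{t+1},m_{t+d+1}),\quad (m_t,v_{t+d+1}),\quad (v_t,v_{t+d-1}) &&\text{if } z=2 .
\end{align*}
Since $\ell(d+1)=\ell(-d)$, we get $r_1(j)=\psi(d)+o(1)$ and $r_2(j)=\psi(-d)+o(1)$, where
\[
\psi(d)=\tfrac13\big(2\omega^{\ell(d)}+\omega^{|d+1|}\big)=
\begin{cases}
\frac12\omega^{d}&\text{if }d\ge1,\\
-\frac12&\text{if }d=0,\\
\frac12\omega^{-d-1}&\text{if }d\le-1 .
\end{cases}
\]

We have $\frac12\omega^l\ge-\frac14$ for all $l\ge0$. So $r_z(j)\ge-\frac14-o(1)$ unless $j\equiv\pm R_z\pmod{3R_z}$. Put $\rho_z(j)=r_z(j)$ for these two residues, and $\rho_z(j)=\max\{r_z(j),-\frac14\}$ for the others. Then $\|\E\,\nu_z(j)-\pi_{\rho_z(j)}\|=o(1)$.

\smallskip\noindent\emph{Step 2: concentration.}
Fix $z$, $j$ and $(a,b)\in\A^2$. Let $S=3R_z\,\nu_z(j)(a,b)$, regarded as a function of $v\in\A^{R+1}$. Changing one letter of $v$ changes at most four letters in a period of $Z_z$. So it changes $S$ by at most $8$.

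Consider two copies of the walk that are at different letters at time $t$. They can be coupled so that at each step they meet with probability $\frac12$, and agree after meeting. The expected number of times from $t$ on at which they differ is at most $2$. Hence the martingale $\E(S\mid v_0,\dots,v_t)$ has increments bounded by $16$. By Azuma's inequality \cite{Azu}, for every $\delta>0$,
\[
\mathbb P\big(|S-\E S|>\delta R\big)\le2\exp\Big(-\frac{\delta^2R^2}{512(R+1)}\Big).
\]
There are only $O(R)$ different counts $S$. So, with probability tending to one, $\|\nu_z(j)-\E\,\nu_z(j)\|\le\eta/2$ for all $z$ and $j$. For large $R$ some admissible $v$ has this property, and the lemma follows from Step 1.
\end{proof}

\subsection{The substitutions}

\begin{dfn}\label{def:good}
A bijective substitution $\theta$ of length $q$ is \emph{$\eps$-good} if it has the following properties.
\begin{enumerate}
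\item[(a)] There is a word $W$ such that, for each $c$, pairwise disjoint occurrences of $W$ cover at least $(1-\eps)q$ positions of $\theta(c)$.
\item[(b)] There is $D\ge1$ such that, for each $c$, we have $\theta(c)_i=\theta(c)_{i+D}$ for at least $(1-\eps)q$ indices $i\in[0,q-D)$.
\item[(c)] For each $|j|<q$ there is $\rho(j)\in[-\frac38,1]$ such that
\[
\Big\|\frac13\sum_{c\in\A}\ \sum_{0\le i,\,i+j<q}\delta_{(\theta(c)_i,\,\theta(c)_{i+j})}-(q-|j|)\,\pi_{\rho(j)}\Big\|\le\eps q .
\]
\item[(d)] Each letter occurs exactly $q/3$ times in each word $\theta(c)$.
\end{enumerate}
\end{dfn}

The essential point is that the bound $-\frac38$ in (c) is larger than $-\frac12$ and does not depend on $\eps$.

\begin{prop}\label{prop:good}
For every $\eps>0$ there is $D\in\N$ such that, for every sufficiently large multiple $q$ of $2D$, there is an $\eps$-good substitution of length $q$.
\end{prop}

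\begin{proof}
Take $R>2/\eps$ and $v$ from Lemma~\ref{lem:random} with $\eta=\eps/2$. The number $D=3R(R+1)$ is a common period of $Z_1$ and $Z_2$. Let $q\ge12D/\eps$ be a multiple of $2D$ and define
\[
\theta(c)_i=\begin{cases}Z_1(i+cR_1)&\text{if }0\le i<q/2,\\ Z_2(i+cR_2)&\text{if }q/2\le i<q.\end{cases}
\]
By Lemma~\ref{lem:sheets}, $\theta$ is bijective and satisfies (d). The complete copies of $W$ cover all but at most $q/(R+1)+6R\le\eps q$ positions, which gives (a). Property (b) holds with at most $2D$ exceptional indices in $[0,q)$.

For (c) we may assume $j\ge0$, because $\pi_\rho$ is invariant under exchanging the coordinates. Fix $c$ and split the range of $i$ into three intervals. On the first, both $i$ and $i+j$ lie in the first half of the word. On the second, both lie in the second half. On the third, $i<q/2\le i+j$. Each of the first two intervals has length $(q/2-j)^+$.

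On each interval the summand is a $D$-periodic function of $i$. So the sum differs by at most $2D$ in norm from the length of the interval times the mean over a period. For the first two intervals these means are $\nu_1(j)$ and $\nu_2(j)$.

For the third interval the mean is $\pi_0$. Indeed, since $3\mid R$,
\[
R(R+1)\equiv R_1\pmod{3R_1},\qquad R(R+1)\equiv0\pmod{3R_2}.
\]
Along the indices $i$, $i+R(R+1)$, $i+2R(R+1)$, the letter read from $Z_2$ therefore stays fixed, while the letter read from $Z_1$ takes all three values. Moreover, the letters of $Z_2$ have equal frequencies.

It follows that the inequality in (c) holds with error at most $6D+\eta q\le\eps q$ and with
\[
\rho(j)=\frac{(q-2j)^+}{q-j}\cdot\frac{\rho_1(j)+\rho_2(j)}2 .
\]
The first factor lies in $[0,1]$. If $j\equiv\pm R_1\pmod{3R_1}$, then $3\mid j$. If $j\equiv\pm R_2\pmod{3R_2}$, then $3\nmid j$. So at least one of $\rho_1(j),\rho_2(j)$ is at least $-\frac14$, and the other is at least $-\frac12$. Hence $\rho(j)\in[-\frac38,1]$.
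\end{proof}

\section{Rank one systems built from three towers}\label{sec:main}

\subsection{The construction}

Let $H_0=1$. For each $n\ge0$, suppose that we are given a bijective substitution $\theta_n$ of length $q_n\ge2$, a height $H_{n+1}$, and integers $p_{n,0}<\dots<p_{n,q_n-1}$. We require the intervals $[p_{n,i},p_{n,i}+H_n)$ to be disjoint and contained in $[0,H_{n+1})$. Put $Q_n=q_0\cdots q_{n-1}$, with $Q_0=1$. The sequence $Q_n/H_n$ is non-increasing, and we assume that its limit $\gamma$ is positive.

\begin{dfn}\label{def:three}
A \emph{three-tower system} with these data is a transformation $T$ of $(X,\mu)$ together with sets $B_n^c$, for $n\ge0$ and $c\in\A$, such that:
\begin{enumerate}
\item[(T1)] for each $n$, the sets $T^tB_n^c$ with $c\in\A$ and $0\le t<H_n$ are pairwise disjoint and have measure $\gamma/(3Q_n)$;
\item[(T2)] $B_n^a$ is the union of the sets $T^{p_{n,i}}B_{n+1}^c$ over all $(c,i)$ with $\theta_n(c)_i=a$;
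\item[(T3)] the sets in (T1), taken over all $n$, generate the $\sigma$-algebra.
\end{enumerate}
We call the sets in (T1) the \emph{$n$-levels}. They form the three \emph{$n$-towers}.
\end{dfn}

Such a system exists, by cutting and stacking. Cut each $n$-tower into $q_n$ columns of equal width. To build the $(n+1)$-tower $c$, place the $i$-th column of the $n$-tower $\theta_n(c)_i$ at height $p_{n,i}$, and fill the gaps with spacers. Since $\theta_n$ is bijective, each column is used exactly once.

By (T2), each $(n+1)$-level is contained in an $n$-level or is disjoint from the $n$-towers. By (T1), the total measure of the $n$-towers tends to one. We use two kinds of stages.
\begin{itemize}
\item Stage $n$ has \emph{type S} if $\theta_n$ is $\eps_n$-good and $p_{n,i}=p_{n,0}+iH_n$ for all $i$.
\item Stage $n$ has \emph{type C} if $\theta_n(c)=ccc$, the positions are $0,\,H_n,\,2H_n+1$, and $H_{n+1}=3H_n+1$. In this case we put $\eps_n=0$.
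\end{itemize}
Finally, let
\[
A_c=B_0^c,\qquad A=A_0\cup A_1\cup A_2,\qquad E=\bigcup_{c\in\A}A_c\times A_c .
\]
Note that $\mu(A)=\gamma$.

\begin{thm}\label{thm:main}
Let $T$ be a three-tower system in which every stage has type S or C and infinitely many stages have type S. Assume that $\sum_n\eps_n\le\frac1{160}$ and $\gamma\ge0.99$. Then $T$ is rigid and has rank one. Moreover, it has a two-to-one ergodic self-joining $\lambda$ such that
\[
\lambda(E)=0\qquad\text{and}\qquad\Delta_k(E)\ge\frac1{16}\quad\text{for all }k\in\Z .
\]
In particular, $\lambda$ is not in the weakly closed convex hull of the off-diagonal joinings.
\end{thm}

We keep these hypotheses for the rest of the section.

\subsection{Rank one and rigidity}

\begin{lem}\label{lem:rank}
The transformation $T$ has rank one and is rigid.
\end{lem}

\begin{proof}
Let stage $n$ have type S, and let $W=W_0\cdots W_{l-1}$ be the word from Definition~\ref{def:good}(a). Let $I_c$ be the set of starting positions of the chosen occurrences of $W$ in $\theta_n(c)$. Put
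\[
C_n=\bigcup_{c\in\A}\ \bigcup_{i\in I_c}T^{p_{n,i}}B_{n+1}^c .
\]
The occurrences are disjoint and the $p_{n,i}$ form a progression of step $H_n$. So the sets $T^tC_n$ with $0\le t<lH_n$ are pairwise disjoint. By (T2),
\[
T^{sH_n+t}C_n\subset T^tB_n^{W_s}\qquad(0\le s<l,\ 0\le t<H_n).
\]
This single tower covers the $n$-towers up to measure $\eps_n$. Hence every union of $n$-levels differs by at most $\eps_n$ from a union of its levels. Since $\eps_n\to0$, property (T3) shows that $T$ has rank one.

Let $D_n$ be the number from Definition~\ref{def:good}(b). Suppose that $\theta_n(c)_i=\theta_n(c)_{i+D_n}$ and $0\le t<H_n$. Then $T^{D_nH_n}$ maps $T^{p_{n,i}+t}B_{n+1}^c$ into the same $n$-level that contains it. Hence $\mu(F\setminus T^{-D_nH_n}F)\le\eps_n$ for every union $F$ of $n$-levels. By (T3), $T$ is rigid along the times $D_nH_n$, with $n$ running over the stages of type S.
\end{proof}

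\subsection{A lower bound for all powers}

Define $f\colon X\to\R^2$ by $f=e_c$ on $A_c$ and $f=0$ outside $A$.

\begin{prop}\label{prop:corr}
For every $k\in\Z$ we have $\int\langle f,f\circ T^k\rangle\,d\mu\ge-\frac25\gamma$.
\end{prop}

\begin{proof}
The function $f$ is constant on each level $T^tB_n^c$. Call this value $F_n^c(t)$, and put $F_n^c(t)=0$ for $t\notin[0,H_n)$. By (T2),
\begin{equation}\label{eq:F}
F_{n+1}^c(t)=\sum_iF_n^{\theta_n(c)_i}(t-p_{n,i}).
\end{equation}
By induction, $F_n^c$ is a unit vector at $Q_n$ points and vanishes elsewhere. Since the substitutions are bijective, induction also gives $\sum_cF_n^c=0$. Define
\[
K_n^{a,b}(k)=\sum_{t\in\Z}\langle F_n^a(t),F_n^b(t+k)\rangle,\qquad
\kappa_n(k)=\frac13\sum_{c\in\A}K_n^{c,c}(k).
\]
Then $|K_n^{a,b}|\le Q_n$, and $K_n^{a,b}(k)=0$ for $|k|\ge H_n$. Also $\sum_{a,b}K_n^{a,b}=0$. So the diagonal entries sum to $3\kappa_n$ and the other entries sum to $-3\kappa_n$. It follows that
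\begin{equation}\label{eq:sym}
\sum_{a,b}\pi_\rho(a,b)\,K_n^{a,b}=\rho\,\kappa_n\qquad\text{for every }\rho .
\end{equation}

\smallskip\noindent\emph{Step 1: a recursion for $\kappa_n$.}
For $d\in\Z$, let $N_n(d)$ be the number of pairs $(i,i')$ with $p_{n,i'}-p_{n,i}=d$. Let
\[
M_{n,d}=\frac13\sum_{c\in\A}\ \sum_{p_{n,i'}-p_{n,i}=d}\delta_{(\theta_n(c)_i,\,\theta_n(c)_{i'})}.
\]
Substituting \eqref{eq:F} in the definition of $\kappa_{n+1}$ gives
\begin{equation}\label{eq:exact}
\kappa_{n+1}(k)=\sum_d\sum_{a,b}M_{n,d}(a,b)\,K_n^{a,b}(k-d).
\end{equation}
There are numbers $\rho_n(d)\in[-\frac38,1]$ such that
\[
\|M_{n,d}-N_n(d)\,\pi_{\rho_n(d)}\|\le\eps_nq_n .
\]
For type S this is Definition~\ref{def:good}(c). For type C it holds with $\rho_n(d)=1$ and no error.

For type S only multiples $d$ of $H_n$ occur, so at most two values of $d$ contribute to \eqref{eq:exact}. Put $g_n(d)=\rho_n(d)N_n(d)$. Using \eqref{eq:sym}, we obtain for both types
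\[
\kappa_{n+1}=g_n*\kappa_n+u_n,\qquad |u_n|\le2\eps_nQ_{n+1},\qquad u_n(k)=0\ \text{ for }|k|\ge H_{n+1}.
\]
Here $*$ is convolution on $\Z$. Since $\kappa_0=\delta_0$, iteration gives
\begin{equation}\label{eq:unroll}
\kappa_L=g_{L-1}*\dots*g_0+\sum_{n=0}^{L-1}g_{L-1}*\dots*g_{n+1}*u_n .
\end{equation}

\smallskip\noindent\emph{Step 2: estimating \eqref{eq:unroll}.}
For $n\le L$, let $P_{n,L}$ be the set of sums $p_{n,i_n}+\dots+p_{L-1,i_{L-1}}$, with $P_{L,L}=\{0\}$. These are the heights at which columns of $n$-towers begin inside an $L$-tower. There are $Q_L/Q_n$ of them, and any two are at least $H_n$ apart. Moreover,
\[
(N_{L-1}*\dots*N_n)(d)=\#\{(p,p')\in P_{n,L}^2:p'-p=d\}.
\]

The interval $[-\frac38,1]$ is closed under multiplication. Therefore
\[
(g_{L-1}*\dots*g_0)(k)\ge-\tfrac38\,(N_{L-1}*\dots*N_0)(k)\ge-\tfrac38\,Q_L .
\]

For the remaining terms we use $|g_n|\le N_n$. For each $p\in P_{n+1,L}$, there are at most two $p'\in P_{n+1,L}$ with $|k-(p'-p)|<H_{n+1}$. Hence
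\[
|(g_{L-1}*\dots*g_{n+1}*u_n)(k)|\le2\eps_nQ_{n+1}\cdot2\,\frac{Q_L}{Q_{n+1}}=4\eps_nQ_L .
\]
Altogether, $\kappa_L(k)\ge-(\frac38+\frac4{160})Q_L=-\frac25Q_L$.

\smallskip\noindent\emph{Step 3: passing to the limit.}
The function $f$ vanishes outside the $L$-towers. In each of these towers, all but at most $|k|$ levels are mapped by $T^k$ to another level of the same tower. By (T1),
\[
\Big|\int\langle f,f\circ T^k\rangle\,d\mu-\gamma\,\frac{\kappa_L(k)}{Q_L}\Big|\le\frac{\gamma|k|}{Q_L}.
\]
Letting $L\to\infty$ completes the proof.
\end{proof}

\subsection{The self-joining}

Let $B_n=B_n^0\cup B_n^1\cup B_n^2$. Let $\mathcal Y_n$ be the finite algebra generated by the sets $T^tB_n$ with $0\le t<H_n$. These algebras increase with $n$. They generate a $\sigma$-algebra $\mathcal Y$, which is $T$-invariant because $\mu(B_n)\to0$. Let $Y$ be the corresponding factor.

\begin{lem}\label{lem:fibres}
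Almost every conditional measure of $\mu$ over $Y$ is uniform on three points. Over the set $A\in\mathcal Y$, one of these points lies in each of $A_0,A_1,A_2$.
\end{lem}

\begin{proof}
Almost every $x$ belongs to the $n$-towers for all large $n$. For such $n$, write $x\in T^{t_n}B_n^{c_n}$. The heights $t_n$ are $\mathcal Y$-measurable. By (T2) we have $c_n=\theta_n(c_{n+1})_i$, where $i$ is determined by $t_{n+1}$. Since the substitutions are bijective, the heights and any one letter $c_n$ determine all the other letters. By (T3), they determine $x$.

On the $L$-towers, $c_L$ is uniformly distributed given $\mathcal Y_L$, by (T1). By bijectivity the same is true of $c_n$ on the $n$-towers, for every $n\le L$. Letting $L\to\infty$, we see that $c_n$ is uniformly distributed given $\mathcal Y$. This proves the first statement. The second is the case $n=0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
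Rank one and rigidity are given by Lemma~\ref{lem:rank}. By Lemma~\ref{lem:fibres}, the relatively independent self-joining over $Y$ can be written as
\begin{equation}\label{eq:lambda}
\mu\times_Y\mu=\tfrac13\Delta_0+\tfrac23\lambda .
\end{equation}
Here $\lambda$ is a two-to-one self-joining, carried by the pairs of distinct points of a fibre. The same lemma gives $\lambda(E)=0$.

From the values of the inner products $\langle e_a,e_b\rangle$,
\[
\int\langle f,f\circ T^k\rangle\,d\mu=\tfrac32\Delta_k(E)-\tfrac12\mu(A\cap T^{-k}A).
\]
Since $\mu(A\cap T^{-k}A)\ge2\gamma-1$, Proposition~\ref{prop:corr} gives
\[
\tfrac32\Delta_k(E)\ge-\tfrac25\gamma+\gamma-\tfrac12\ge0.094 .
\]
Thus $\Delta_k(E)\ge\frac1{16}$ for all $k$. The set $E$ is a finite union of rectangles, so this bound passes to convex combinations and to weak limits.

It remains to show that $\lambda$ is ergodic. Suppose that $F$ is a $T\times T$-invariant set with $0<\lambda(F)<1$. The conditional probability of $F$ given the first coordinate is a $T$-invariant function with values in $\{0,\frac12,1\}$. As $T$ is ergodic, this function equals $\frac12$ almost everywhere. The same holds for the second coordinate. So $2\lambda|_F$ is the self-joining carried by the graph of a transformation that commutes with $T$. By Theorem~\ref{thm:king}(1), it is a weak limit of off-diagonal joinings. This is impossible, because it gives measure zero to $E$.
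\end{proof}

\section{Examples}\label{sec:examples}

In this section we fix positive numbers $\eps_n$ with $\sum_n\eps_n\le\frac1{160}$, to be used at the stages of type S.

\subsection{Toeplitz systems}

\begin{thm}\label{thm:toeplitz}
Every infinite odometer is the maximal equicontinuous factor of a uniquely ergodic Toeplitz subshift of topological rank at most three with the following properties. With respect to its invariant measure, the subshift is rigid and has rank one. It has a two-to-one ergodic self-joining that is not in the weakly closed convex hull of the off-diagonal joinings.
\end{thm}

\begin{proof}
Write the odometer as $\varprojlim\Z/H_n\Z$ with $H_0=1$. After telescoping, the ratios $s_n=H_{n+1}/H_n$ are as large as we wish. By Proposition~\ref{prop:good}, we may therefore choose $\eps_n$-good substitutions $\theta_n$ whose lengths satisfy
\[
(1-\eps_n)s_n\le q_n\le s_n-2 .
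\]
Then $\gamma=\prod_nq_n/s_n\ge1-\frac1{160}$. Consider the ordered Bratteli diagram defined by the substitutions
\[
\sigma_n(c)=0\;\theta_n(c)\;0^{\,s_n-q_n-1},
\]
and let $T$ be its Vershik map. The towers at level $n+1$ of the diagram have height $H_n$. The edge labels define a factor map onto the given odometer. The fibre over zero consists of the unique minimal path. So this extension is almost one-to-one, and the odometer is the maximal equicontinuous factor.

Let $\mu$ be an invariant probability measure. Let $\mu_n(a)$ be the measure of a cylinder ending at $a\in V_{n+1}$. By Definition~\ref{def:good}(d), the number $b_n(a)$ of occurrences of $a$ in $\sigma_n(c)$ does not depend on $c$. Hence
\[
\mu_n(a)=b_n(a)\sum_c\mu_{n+1}(c)=\frac{b_n(a)}{H_{n+1}} .
\]
So $\mu$ is unique.

Call an edge \emph{inner} if it corresponds to a letter of the middle block $\theta_n(c)$ of $\sigma_n(c)$. Let $B_n^c$ be the set of paths that begin with the minimal path to $c\in V_{n+1}$ and use only inner edges afterwards. For $L>n$, Definition~\ref{def:good}(d) shows that there are $Q_L/(3Q_n)$ paths of inner edges from $c\in V_{n+1}$ to each vertex of $V_{L+1}$. Thus
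\[
\mu(B_n^c)=\lim_{L\to\infty}\frac{Q_L}{3Q_nH_L}=\frac{\gamma}{3Q_n}.
\]
This gives (T1). Property (T2) holds with $p_{n,i}=(i+1)H_n$. Each $n$-level lies in a cylinder of length $n+1$, and the $n$-towers have total measure tending to one. This gives (T3).

So $(T,\mu)$ is a three-tower system with all stages of type S, and Theorem~\ref{thm:main} applies. All ergodic self-joinings of an odometer are one-to-one, so $T$ is not conjugate to an odometer. By Theorem~\ref{thm:DMGJ}, it is conjugate to a Toeplitz subshift.
\end{proof}

The same example shows that the weight $\frac12$ in Ryzhikov's theorem cannot be replaced by a number close to one.

\begin{cor}\label{cor:weight}
Let $T$ and $\lambda$ be as in Theorem~\ref{thm:toeplitz}. If a weak limit $\lambda'$ of off-diagonal joinings satisfies $\lambda'\ge a\lambda$, then $a\le\frac{15}{16}$.
\end{cor}

\begin{proof}
We may assume $a>0$. Each set $T^tB_n$ is defined by conditions on the edge labels, and these sets determine the labels almost everywhere. So the factor $Y$ is the odometer.

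Let $\Delta_{k_i}\to\lambda'$. Passing to a subsequence, we may assume that $k_i$ converges to an element $g$ of the odometer. Then $\lambda'$ projects to the graph of the translation by $g$. This projection charges the diagonal, so $g=0$.

By Lemma~\ref{lem:fibres}, $\lambda'$ is then absolutely continuous with respect to $\mu\times_Y\mu$. Both measures on the right of \eqref{eq:lambda} are ergodic. Hence $\lambda'=b\lambda+(1-b)\Delta_0$ with $b\ge a$. Finally, $\frac1{16}\le\lambda'(E)\le1-b$.
\end{proof}

\begin{rem}
Consider the two rigidity criteria of \cite[Section~4]{BKOR} for measures extended from an odometer subdiagram. In both, the towers over the vertices of the odometer give flat stacks along a subsequence. By Theorem~\ref{thm:king}(2), the systems of Theorem~\ref{thm:toeplitz} do not have flat stacks. So these rigid rank one Toeplitz systems are not measure-theoretically isomorphic to any system covered by those two criteria.
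\end{rem}

\subsection{Weakly mixing systems and flows}

The eigenfunctions in the previous example play no essential role.

\begin{thm}\label{thm:wm}
There is a weakly mixing, rigid, rank one transformation with a two-to-one ergodic self-joining that is not in the weakly closed convex hull of the off-diagonal joinings.
\end{thm}

\begin{proof}
For even $n$, take a stage of type S with $q_n\ge1/\eps_n$, $p_{n,i}=iH_n$ and $H_{n+1}=q_nH_n$. For odd $n$, take a stage of type C. Since $H_n\ge q_{n-1}$,
\[
\gamma=\prod_{n\text{ odd}}\frac{3H_n}{3H_n+1}\ge1-\sum_{n\text{ odd}}\frac1{q_{n-1}}\ge0.99 .
\]
So Theorem~\ref{thm:main} applies, and only weak mixing remains to be shown.

Suppose that $\varphi\circ T=\zeta\varphi$ with $|\varphi|=1$. Let $\varphi_n$ be the conditional expectation of $\varphi$ on the algebra generated by the $n$-levels. By (T3), $\|\varphi-\varphi_n\|_1\to0$. For odd $n$ and $i=0,1$, the set
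\[
X_{n,i}=\bigcup_{c\in\A}\ \bigcup_{0\le t<H_n}T^{p_{n,i}+t}B_{n+1}^c
\]
has measure at least $\gamma/3$. The map $T^{H_n+i}$ sends each point of $X_{n,i}$ into its own $n$-level. So $\varphi_n\circ T^{H_n+i}=\varphi_n$ on $X_{n,i}$, and
\[
\frac\gamma3\,|\zeta^{H_n+i}-1|\le2\|\varphi-\varphi_n\|_1\longrightarrow0\qquad(i=0,1).
\]
Hence $\zeta=1$. As $T$ is ergodic, it is weakly mixing.
\end{proof}

King's question for flows is considered in \cite{JRR}. There the off-diagonal joinings $\Delta_t$ are indexed by $t\in\R$.

\begin{cor}\label{cor:flow}
There is a rank one flow with a two-to-one ergodic self-joining that is not in the weakly closed convex hull of $\{\Delta_t:t\in\R\}$.
\end{cor}

\begin{proof}
Take the suspension flow with roof $1$ over a transformation from Theorem~\ref{thm:main}. The suspensions of the rank one towers show that this flow has rank one. Let $\tilde\lambda$ be the image of $\lambda\times\mathrm{Leb}$ under $(x,y,s)\mapsto((x,s),(y,s))$. It is a two-to-one self-joining. It is ergodic, because it is the suspension of $(T\times T,\lambda)$.

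Let $\tilde E=\bigcup_c(A_c\times[0,1))^2$. Then $\tilde\lambda(\tilde E)=0$. For $t=k+s$ with $k\in\Z$ and $0\le s<1$,
\[
\Delta_t(\tilde E)=(1-s)\Delta_k(E)+s\,\Delta_{k+1}(E)\ge\tfrac1{16}. \qedhere
\]
\end{proof}

\section{Open problems}\label{sec:open}

\begin{enumerate}
\item Find the largest $a$ such that, for every ergodic self-joining $\lambda$ of every rank one transformation, some weak limit of off-diagonal joinings dominates $a\lambda$. Ryzhikov's theorem and Corollary~\ref{cor:weight} give $\frac12\le a\le\frac{15}{16}$.

\item Our joining comes from a proper factor. Does King's question have a positive answer for prime rank one transformations, or for mildly mixing ones?

\item Is there a counterexample among the Toeplitz subshifts of topological rank two? Is there one among the interval exchange transformations of rank one?
\end{enumerate}

\end{document}
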